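\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{Remarks}[prop]{Remarks}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\CP{{\mathbb{CP}}}
\def\cO{{\mathcal O}}
\def\cJ{{\mathcal J}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\ostd{{\omega_{\rm std}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\begin{document}

\title{Hyperpencils on symplectic manifolds of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gompf showed that a hyperpencil on a closed manifold determines an isotopy
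class of symplectic forms. He conjectured that all sufficiently large multiples
of any integral symplectic form arise in this way, as follows in dimensions
$\le6$ from work of Donaldson and Auroux. The conjecture is proved here in all
dimensions. Hence a closed manifold is symplectic exactly when it carries a
hyperpencil. More generally, a closed integral symplectic $2n$-manifold is shown
to carry linear $m$-systems for every $m\le n$. The main step converts
approximately holomorphic maps into maps with exactly complex linear derivative,
by means of a holomorphic Lagrangian correspondence between the
complexifications of source and target.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety of complex dimension $n$ is swept out by curves,
the fibers of a generic linear projection to $\CP^{n-1}$. Gompf \cite{G1}
extracted from this picture a structure of differential topology, the
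\emph{hyperpencil} (Definition~\ref{de:hyp}), and showed that it remembers the
symplectic form. For a closed, oriented manifold $X$, his main theorem provides
a canonical map
\[
\Omega:\cP(X)\to\cS(X)
\]
from deformation classes of hyperpencils to isotopy classes of symplectic forms.
To turn this into a characterization of symplectic manifolds, one needs to know
that the image of $\Omega$ is large. This is Conjecture~1.2 of \cite{G1}. As
noted there, it follows in dimension~4 from Donaldson's Lefschetz pencils
\cite{D2}, and in dimension~6 from Auroux's maps to $\CP^2$ \cite{A2}. To our
knowledge it has remained open in every higher dimension. We prove it, with
Gompf's definitions unchanged.

\begin{thm}\label{thm:conj}
If $\omega$ is an integral symplectic form on a closed manifold $X$ of any
dimension, then for every sufficiently large integer $k$ there is a hyperpencil
on $X$ that $\Omega$ sends to the isotopy class of $k\omega$.
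\end{thm}

Every symplectic form can be approximated by forms with rational cohomology
class. Thus the conditional statements \cite[Proposition~1.3 and
Corollary~1.4]{G1} now hold without restriction:

\begin{cor}
A closed manifold $X$ has a symplectic form exactly when it has a hyperpencil
(for some orientation). The positive rational multiples of the classes in
$\Omega(\cP(X))$ are precisely the isotopy classes of rational symplectic forms.
\end{cor}

Theorem~\ref{thm:conj} comes from the case $m=n-1$ of our Main
Theorem~\ref{thm:main}, which constructs maps from a symplectic $2n$-manifold
(minus a base locus) to $\CP^m$ for every $1\le m\le n$. These are linear
$m$-systems in the sense of \cite{G2}, where their existence for all $m$ is put
forward as an expectation. The cases $m=1$ and $m=2$ are due to Donaldson
\cite{D2} and Auroux \cite{A1}, \cite{A2}. For $m=n$ we obtain a map
$X\to\CP^n$ with finite fibers and complex linear derivative, an analog in all
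dimensions of the branched coverings of $\CP^2$ in \cite{A1}.

We also enlarge the domain of $\Omega$. The definition of a hyperpencil imposes
two technical conditions at a critical point: it must be \emph{wrapped}, and a
local almost-complex structure must be \emph{compatible} with the map, rather
than just \emph{tame}. Whether taming suffices is left open in
\cite[Remark~2.5(e)]{G1} and again in \cite{G3}.

\begin{thm}\label{thm:weak}
Gompf's main theorem \cite[Theorem~2.11]{G1} remains true in all dimensions
after either one of the following changes.
\begin{itemize}
\item[(a)] The requirement that critical points be wrapped is deleted from the
definitions of hyperpencils and their deformations.
\item[(b)] Compatibility is replaced by taming throughout.
\end{itemize}
\end{thm}

The proof of the Main Theorem starts from Donaldson's approximately holomorphic
sections \cite{D1}. Auroux \cite{A3} showed that their jets can be made
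uniformly transverse to very general stratifications, so that the resulting maps
to $\CP^m$ are close, on a small scale, to generic holomorphic maps. This is not
enough to produce a hyperpencil. At a critical point, an arbitrarily small
antiholomorphic term can destroy the existence of a suitable almost-complex
structure. For $m\le2$, the singularities are simple enough to be repaired one
type at a time \cite{D2}, \cite{A1}, \cite{A2}. In high dimensions there is no
finite list of local models from which to proceed.

Our main tool, Theorem~\ref{thm:tool}, makes the repair at all critical points
at once, and uses no information about them. We make $X$ real-analytic and pass
to the complexifications $X^\C$ and $Y^\C$ of $X$ and $Y=\CP^m$. The sections
determine a complex submanifold of $X^\C\times Y^\C$ that is nearly Lagrangian,
and Moser's method \cite{M} moves it to a Lagrangian submanifold $\Lambda$. The
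part of $\Lambda$ lying over the real locus $Y\subset Y^\C$ is parametrized by
$X$ minus a neighborhood of the base locus, and its projection to $Y$ is the
required map. Since $\Lambda$ is complex, the derivative of this map is complex
linear for suitable structures, and its fibers are analytic sets. Since
$\Lambda$ is Lagrangian, the structure on the target is compatible with the
symplectic form. Complex Lagrangian relations have long served as substitutes
for complex structures in microlocal analysis, notably in the work of Boutet de
Monvel and Guillemin \cite{BG}, although we need none of that theory. In place
of explicit estimates we use limits of rescaled sections, following Mohsen
\cite{Mo}.

We do not obtain holomorphic normal forms for the maps at their critical points,
and we do not address Gompf's second conjecture \cite[Conjecture~1.5]{G1}, which
concerns the fibers of $\Omega$.

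Symplectic manifolds are oriented by their forms, and almost-complex structures
are required to induce the given orientation. The Fubini--Study form $\ostd$ on
a projective space is scaled to represent the hyperplane class $h$. Standard
complex structures are denoted by $i$. The product $z\cdot w=\sum z_jw_j$ is
complex \emph{bilinear}.

\section{The main theorem}

We first recall the necessary notions from \cite[Section~2]{G1}.

\begin{de}
Let $f:X\to Y$ be a smooth map and $\omega$ a 2-form on $Y$. An almost-complex
structure $J$ on $X$ is \emph{$(\omega,f)$-tame} if $f^*\omega(v,Jv)>0$ whenever
$df(v)\ne0$. It is \emph{$(\omega,f)$-compatible} if it also preserves
$f^*\omega$. When $f$ is the identity one says \emph{$\omega$-tame} and
\emph{$\omega$-compatible}, and these terms apply equally to complex structures
on symplectic vector bundles.

For $p\in X$, let $P_p\subset\ker df_p$ be the set of limits of vectors
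$v_j\in\ker df_{p_j}$, where the $p_j$ are regular points tending to $p$. The
point $p$ is \emph{wrapped} if the span of $P_p$ has real codimension at most 2
in $\ker df_p$.
\end{de}

\begin{de}\label{de:hyp}
Let $X$ be a closed, oriented $2n$-manifold and $B\subset X$ a finite set. A
smooth map $f:X-B\to\CP^{n-1}$ is a \emph{hyperpencil} with \emph{base locus}
$B$ if the following hold.
\begin{itemize}
\item[(1)] Each point of $B$ is the center of an orientation-preserving chart
into $\C^n$ in which $f$ is projectivization.
\item[(2)] Every critical point is wrapped, and near it there is a continuous
$(\ostd,f)$-compatible almost-complex structure.
\item[(3)] For each $y$, the closure $\Sigma_y$ of $f^{-1}(y)$ in $X$ contains
finitely many critical points, and after these are removed, every component of
what remains meets $B$.
\end{itemize}
\end{de}

Theorem~\ref{thm:conj} is trivial for $n\le1$ under the conventions of
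\cite[Remark~2.5(a)]{G1}, so we assume $n\ge2$. Then $f^*h$ extends uniquely to
a class $c_f\in H^2(X;\R)$. We need only the following description of $\Omega$.

\begin{thm}[{Gompf \cite[Theorem~2.11(c)]{G1}}]\label{thm:gompf}
Let $f$ be a hyperpencil on $X$, and $\omega$ a symplectic form with
$[\omega]=c_f$. If $\omega$ tames a continuous almost-complex structure on $X$
that is $(\ostd,f)$-compatible on $X-B$, then $\Omega$ sends the deformation
class of $f$ to the isotopy class of $\omega$.
\end{thm}

Here is our Main Theorem.

\begin{thm}\label{thm:main}
Let $(X,\omega)$ be a closed, integral symplectic $2n$-manifold, and let
$1\le m\le n$. For every sufficiently large $k$ there are a smooth $\omega$-tame
almost-complex structure $J$ on $X$, a closed $J$-complex submanifold $B$ of
real codimension $2m+2$ (empty if $m=n$), a smooth map $f:X-B\to\CP^m$, and a
smooth $\ostd$-compatible complex structure $I$ on $f^*T\CP^m$, with the
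following properties.
\begin{itemize}
\item[(a)] $df\circ J=I\circ df$. In particular, $J$ is $(\ostd,f)$-compatible
on $X-B$.
\item[(b)] For some complex line bundle $L_B\to B$, a neighborhood of $B$ is
identified with a neighborhood of the zero section of $L_B\otimes\C^{m+1}$ so
that $f$ is projectivization on each fiber. The identification is $J$-linear on
the normal bundle of $B$.
\item[(c)] $f^*h=k[\omega]$ in $H^2(X-B;\R)$.
\item[(d)] Each fiber of $f$ contains finitely many critical points. Each
critical point has a neighborhood with a smooth embedding into a complex
manifold that carries the fibers of $f$ onto locally closed complex analytic
sets.
\item[(e)] If $m<n$, then $P_p=\ker df_p$ for every $p\in X-B$.
\end{itemize}
\end{thm}

\begin{Remarks}
(a) The structure $I$ depends on the point of $X$, and not just on its image in
$\CP^m$. This freedom is built into Gompf's definition of compatibility.
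\smallskip

\noindent(b) Properties (a) and (b) make $(f,J)$ a linear $m$-system
\cite[Definition~1.2]{G2}. When $m=n$, the analytic sets in (d) are
0-dimensional away from finitely many points, so all fibers of $f$ are finite.
\end{Remarks}

\begin{proof}[Proof of Theorem~\ref{thm:conj}, assuming Theorem~\ref{thm:main}]
Take $m=n-1$. Condition (1) of Definition~\ref{de:hyp} is (b), Condition (2)
follows from (a) and (e), and the finiteness in Condition (3) is part of (d).

By (a) and (b), the complement of the critical points in
$\Sigma_y=f^{-1}(y)\cup B$ is a smooth $J$-complex curve. Suppose that some
component $\Sigma$ of it misses $B$. By (d), near a critical point the fiber is
identified with a complex analytic curve. It is therefore a finite union of
smoothly parametrized disks, which are embedded and disjoint away from their
centers. Filling in these centers, we obtain from $\Sigma$ a closed surface
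$\hat\Sigma$, oriented by $J$, with a smooth map to $X-B$ whose image lies in
$f^{-1}(y)$. Then $\int_{\hat\Sigma}\omega>0$ because $J$ is $\omega$-tame. But
$f$ is constant on $\hat\Sigma$, so this integral vanishes by (c). This
contradiction shows that $f$ is a hyperpencil.

Finally, $c_f=[k\omega]$ by (c), so Theorem~\ref{thm:gompf} applies to
$k\omega$.
\end{proof}

\section{Proof of the Main Theorem~\ref{thm:main}}

We may assume $X$ is connected. We begin by making it real-analytic. By the
theorem of Gromov and Tischler \cite{Gr}, \cite{Ti}, there is an embedding of
$X$ in some $\CP^N$ that pulls $\ostd$ back to $\omega$. Give $X$ a
real-analytic structure and $C^1$-approximate the embedding by a real-analytic
one \cite{W}. The new pullback of $\ostd$ is close to $\omega$ and cohomologous
to it, hence isotopic to it \cite{M}. Thus we may assume that
\[
X\subset\CP^N\text{ is a real-analytic submanifold, and }\omega=\ostd|X.
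\]
Let $q$ be the Riemannian metric on $X$ induced by the quotient metric on
$\CP^N=S^{2N+1}/S^1$, and abbreviate $q(a,a)$ to $q(a)$. Polar decomposition of
$\omega$ with respect to $q$ gives a real-analytic, $\omega$-compatible
almost-complex structure $J_0$ that preserves $q$. Set
$g=\omega(\cdot,J_0\cdot)$.

Let $L=\cO(1)|X$. A section of $L^k$ is a function $s$ of unit vectors
$z\in\C^{N+1}$ over $X$ satisfying $s(e^{it}z)=e^{ikt}s(z)$. In terms of a local
unit lift $z$ of $X$, the standard connection is
$\nabla s=ds-k(\bar z\cdot dz)s$, and
\begin{equation}\label{eq:curv}
d(\bar z\cdot dz)=2\pi i\,\omega.
\end{equation}
A sequence of sections $s_k$ of $L^k\otimes\C^{m+1}$, defined for all large $k$,
is \emph{asymptotically holomorphic} if for each $r\ge0$ there is a constant
$C_r$ with
\[
|\nabla^rs_k|\le C_r,\qquad|\nabla^r\bar\partial_{J_0}s_k|\le C_rk^{-1/2},
\]
where norms are taken in the metric $kg$. Away from its zeros, $s_k$ defines a
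map $[s_k]$ to $Y=\CP^m$.

Next we complexify. Regard $\CP^N$ as the real locus $[w]=[\bar z]$ of the
complex manifold
\[
(\CP^N)^\C=\{([z],[w])\in\CP^N\times\CP^N\mid z\cdot w\ne0\}.
\]
By \eqref{eq:curv}, the holomorphic extension of $2\pi i\,\ostd$ is
\begin{equation}\label{eq:ext}
d\Bigl(\frac{w\cdot dz}{w\cdot z}\Bigr)=-d\Bigl(\frac{z\cdot dw}{w\cdot z}\Bigr).
\end{equation}
Define $Y^\C$ in the same way, writing its points as $([u],[v])$. The
submanifold $X$ has a complexification $X^\C\subset(\CP^N)^\C$, a locally closed
complex submanifold of complex dimension $2n$. We take it small enough that $g$,
$\omega$ and $J_0$ extend holomorphically and nondegenerately, and we use the
same letters for the extensions. Then $TX^\C=V'\oplus V''$, where $V'$ and $V''$
are the eigenbundles of $J_0$ for the eigenvalues $i$ and $-i$. They are
holomorphic of rank $n$, and they are isotropic because $J_0$ preserves
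$\omega$.

We now describe the charts in which all computations are made. A \emph{frame}
will mean a point $p\in X$, together with a unit vector $\hat p$ over $p$ and a
unitary identification of $\C^n$ with $(T_pX,J_0,g)$. Given a frame, lift the
exponential map of $g$ at $p$ to a map $z$ into the unit sphere, with
$z(0)=\hat p$, that is horizontal along rays. Put $w=\bar z$. These maps are
real-analytic, jointly with the frame, and the space of frames is compact. We
regard $\C^n$ as the real locus $\xi=\bar x$ in $\C^{2n}=\{(x,\xi)\}$. Then $z$
and $w$ extend holomorphically to a fixed ball in $\C^{2n}$, with bounds
independent of the frame, and $z\cdot w=1$. Define
\[
z_k(x,\xi)=z(x/\sqrt k,\xi/\sqrt k),\qquad w_k(x,\xi)=w(x/\sqrt k,\xi/\sqrt k).
\]
The pair $([z_k],[w_k])$ is a holomorphic chart for $X^\C$, defined on a ball of
radius proportional to $\sqrt k$. Its restriction to the real locus is a chart
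for $X$ with coordinate $x$. In these charts, as $k\to\infty$, the tensors $kg$,
$k\omega$ and $J_0$ converge uniformly on compact subsets of $\C^{2n}$ to the
standard constant ones. In particular, $V'$ tends to the span of the
$x$-directions and $V''$ to that of the $\xi$-directions. Since $w\cdot dz$
annihilates the radial vector field, \eqref{eq:curv} also gives
\begin{equation}\label{eq:conn}
k\,w_k\cdot dz_k\longrightarrow\tfrac\pi2(\xi\cdot dx-x\cdot d\xi).
\end{equation}

\begin{de}[cf.\ \cite{Mo}]
Let $(s_k)$ be asymptotically holomorphic. A \emph{rescaling} consists of an
infinite set of integers $k$ and a convergent sequence of frames indexed by
them, with centers $p_k$, such that the functions $s_k(z_k(x,\bar x))$ converge
in $C^\infty$ on compact subsets of $\C^n$. We write their limit as
$e^{-\pi|x|^2/2}\sigma(x)$, and call $\sigma:\C^n\to\C^{m+1}$ the \emph{limit}
of the rescaling.
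\end{de}

By \eqref{eq:conn}, along a rescaling we have
\begin{equation}\label{eq:nabla}
\nabla s_k\longrightarrow e^{-\pi|x|^2/2}\bigl(d\sigma-\pi(\bar x\cdot dx)\sigma\bigr).
\end{equation}
Since $\bar\partial_{J_0}s_k\to0$, it follows that $\sigma$ is holomorphic. By
the Arzel\`a--Ascoli Theorem, any sequence of frames with $k\to\infty$ has a
subsequence that is a rescaling. This yields a principle that we use repeatedly:
\begin{itemize}
\item[$(*)$] \emph{To prove an assertion about pairs $(k,p)$ for all large $k$
and all $p\in X$, it suffices to prove that along each rescaling it holds for
$(k,p_k)$ when $k$ is large.}
\end{itemize}
Convergence along a rescaling always refers to the above charts.

We need two lemmas, whose proofs are postponed to Section~\ref{sec:lemmas}. The
first replaces the sections by polynomials, which make sense on $X^\C$.

\begin{lem}\label{lem:poly}
For any asymptotically holomorphic sequence $(s_k)$, there are homogeneous
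polynomial maps $Q_k:\C^{N+1}\to\C^{m+1}$ of degree $k$ such that, along every
rescaling,
\[
Q_k(z_k(x,\xi))\longrightarrow e^{-\pi x\cdot\xi/2}\sigma(x)
\]
uniformly on compact subsets of $\C^{2n}$.
\end{lem}

The second is an application of Auroux's transversality theorem.

\begin{lem}\label{lem:generic}
There are an asymptotically holomorphic sequence $(s_k)$ and a number $\delta>0$
such that the limit $\sigma$ of every rescaling has the following properties,
where $F$ denotes $[\sigma]$ read in an affine chart of $Y$.
\begin{itemize}
\item[(G1)] If $|\sigma(0)|\le4\delta$, then $d\sigma_0$ is onto.
\item[(G2)] If $\sigma(0)\ne0$, then the map $x\mapsto dF_x\in\Hom(\C^n,\C^m)$
is transverse at $0$ to the manifold of matrices having the same rank as $dF_0$.
\item[(G3)] If $\sigma(0)\ne0$, then some punctured neighborhood of $0$ contains
no critical point of $F$ lying in $F^{-1}(F(0))$.
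\end{itemize}
\end{lem}

\noindent
For $m=n$, (G1) just says that $|\sigma(0)|>4\delta$.

The next theorem is our main tool. Only its last part involves any
transversality.

\begin{thm}\label{thm:tool}
Let $(s_k)$ be asymptotically holomorphic, let $\delta>0$, and set
$U_k=\{|s_k|>\delta\}\subset X$. For all large $k$ there are a smooth map
$\hat f_k:U_k\to Y$, a smooth almost-complex structure $\hat J_k$ on $U_k$, and
a smooth $\ostd$-compatible complex structure $\hat I_k$ on $\hat f_k^*TY$, such
that:
\begin{itemize}
\item[(a)] $d\hat f_k\circ\hat J_k=\hat I_k\circ d\hat f_k$.
\item[(b)] Along every rescaling with $|\sigma(0)|>\delta$, the triple
$(\hat f_k,\hat I_k,\hat J_k)$ converges to $([\sigma],i,i)$ in $C^\infty$ near
$0$.
\item[(c)] Each point of $U_k$ has a neighborhood with a smooth embedding into a
complex manifold that carries the fibers of $\hat f_k$ onto locally closed
complex analytic sets.
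\item[(d)] If the limit of every rescaling satisfies {\rm(G3)}, then the
critical points in a fiber of $\hat f_k$ have no accumulation point in $U_k$.
\end{itemize}
\end{thm}

\begin{proof}
\emph{Step 1: A primitive of the symplectic form.}
With $Q_k$ as in Lemma~\ref{lem:poly}, consider the expression
\[
\theta_k=\frac{d\bigl(v\cdot Q_k(z)\bigr)}{v\cdot Q_k(z)}
-k\,\frac{w\cdot dz}{w\cdot z}-\frac{u\cdot dv}{u\cdot v}.
\]
It is unchanged when any of $z,w,u,v$ is multiplied by a nonvanishing function.
Hence it defines a holomorphic 1-form on the open subset of $X^\C\times Y^\C$
where $v\cdot Q_k(z)\ne0$. By \eqref{eq:ext},
\begin{equation}\label{eq:dtheta}
d\theta_k=2\pi i\,(\ostd-k\omega),
\end{equation}
where $\ostd$ and $\omega$ are pulled back from $Y^\C$ and $X^\C$, respectively.

Along a rescaling, Lemma~\ref{lem:poly} and \eqref{eq:conn} show that $\theta_k$
converges to
\begin{equation}\label{eq:limit}
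\theta_\infty=\sum_{j=1}^n\Bigl(\frac{v\cdot\partial_j\sigma(x)}{v\cdot\sigma(x)}
-\pi\xi_j\Bigr)dx_j
+\Bigl(\frac{\sigma(x)}{v\cdot\sigma(x)}-\frac{u}{u\cdot v}\Bigr)\cdot dv .
\end{equation}
The convergence is uniform on compact subsets of
$M_\infty=\{v\cdot\sigma(x)\ne0\}\subset\C^{2n}\times Y^\C$. It includes all
derivatives, since the forms are holomorphic. The zero set of $\theta_\infty$ is
\[
\Lambda_\infty=\Bigl\{[u]=[\sigma(x)],\quad
\xi_j=\frac{v\cdot\partial_j\sigma(x)}{\pi\,v\cdot\sigma(x)}\Bigr\},
\]
a complex manifold of dimension $n+m$ parametrized by $(x,[v])$. Its part over
the real locus $Y=\{[v]=[\bar u]\}$ is parametrized by $x$ alone, through the
map
\[
\Psi_\infty(x)=\Bigl(x,\ \frac{\bar\sigma\cdot\partial\sigma}{\pi|\sigma|^2}(x),\
[\sigma(x)]\Bigr)\in\C^{2n}\times Y,\qquad\sigma(x)\ne0 .
\]

\emph{Step 2: The Lagrangian correspondence.}
The form $\theta_\infty$ has so large a zero set because half of its components
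vanish identically. We modify $\theta_k$ to have the same feature. Let $\Pi$ be
the projection of $T(X^\C\times Y^\C)$ onto $V''$ along $V'\oplus TY^\C$, and
set
\[
\theta_k''=\theta_k\circ\Pi,\qquad\theta_k'=\theta_k-\theta_k''.
\]
Since $\theta_k$ has no $du$ terms, $\theta'_k$ is a section of the holomorphic
bundle $E$ of covectors that annihilate both $V''$ and the $[u]$-directions.
This bundle has rank $n+m$. Since \eqref{eq:limit} has no $d\xi$ terms,
$\theta_k''\to0$ along every rescaling.

For $0\le t\le1$ let $\Theta_t=d\theta_k-t\,d\theta_k''$. Wherever $\Theta_t$ is
nondegenerate, define a holomorphic vector field $\nu_t$ by
$\iota_{\nu_t}\Theta_t=\theta_k''$. Let $M_k$ be the open set of points from
which the flow of $\nu_t$ exists for $0\le t\le1$, and let $\psi_k$ be the
time-one map on $M_k$. It is biholomorphic onto its image. Since
$\frac d{dt}\Theta_t+d\iota_{\nu_t}\Theta_t=0$, we have
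$\psi_k^*d\theta_k'=d\theta_k$. Thus
\[
\lambda_k=\psi_k^*\theta_k'
\]
is a holomorphic 1-form on $M_k$ with $d\lambda_k=d\theta_k$, and it is a
section of the subbundle $E_k=\psi_k^*E$ of the cotangent bundle. Let
$\Lambda_k$ be its zero set. Near any point where this section of $E_k$ vanishes
transversely, $\Lambda_k$ is a complex manifold of dimension $n+m$. There
$\lambda_k$, and hence $d\lambda_k$, pulls back to zero on $\Lambda_k$. By
\eqref{eq:dtheta},
\begin{equation}\label{eq:lag}
\ostd=k\omega\quad\text{on }T\Lambda_k .
\end{equation}

Along a rescaling, $\Theta_t$ tends to the nondegenerate form $d\theta_\infty$,
so $\nu_t\to0$, uniformly in $t$ and on compact subsets of $M_\infty$. Therefore
each such subset eventually lies in $M_k$, and $\psi_k$ tends to the identity.
Consequently $\lambda_k\to\theta_\infty$, and $E_k$ tends to the bundle spanned
by the $dx$ and $dv$ covectors, in both cases with all derivatives.

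\emph{Step 3: The map.}
We parametrize $\Lambda_k\cap(X^\C\times Y)$ by points of $X$. Fix $R$ with
$\pi R\delta/2>\sup_{k,p}|\nabla s_k(p)|$. For $p\in X$ with
$|s_k(p)|>\delta/2$, let
\[
N_p=D_p\times D'_p\subset X^\C\times Y.
\]
Here $D_p$ is the disk $\{x=0,\ |\xi|\le R\}$ in a chart centered at $p$, which
does not depend on the frame at $p$. The set $D'_p$ consists of the lines in
$\C^{m+1}$ making an angle at most $\pi/4$ with $[s_k(p)]$. The real dimension
of $N_p$ is $2n+2m$, the real rank of $E_k$.

We claim that for large $k$, each $N_p$ lies in $M_k$, and the section
$\lambda_k$ of $E_k|N_p$ has exactly one zero, which is interior and
nondegenerate. These conditions are stable under $C^1$-small perturbations. So
by $(*)$, it suffices to check them for $\theta_\infty$ when
$|\sigma(0)|\ge\delta/2$. Choose unitary coordinates on $\C^{m+1}$ with
$\sigma(0)$ on the first axis, and write $u=(1,a)$ and $v=(1,\bar a)$ with
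$|a|\le1$. Then $v\cdot\sigma(0)\ne0$. At $x=0$, the $dv$ components of
\eqref{eq:limit} are $-a/(1+|a|^2)$, which has a single, nondegenerate zero at
$a=0$. The $dx$ components are $-\pi\xi$ plus a function of $a$. So the only
zero is $\Psi_\infty(0)$, and it is nondegenerate. It satisfies $|\xi|<R$ by
\eqref{eq:nabla} and the choice of $R$. This proves the claim.

Denote the zero in $N_p$ by $\Psi_k(p)$. It depends smoothly on $p$ by the
Implicit Function Theorem. We define $\hat f_k$ to be the $Y$-component of
$\Psi_k|U_k$.

Consider a rescaling with $|\sigma(0)|\ge\delta$. The disk $D_p$ is the image of
a ball in $V''_p$ under the holomorphic exponential map of $kg$. Since $kg$ and
$J_0$ tend to constant tensors, the disks attached to the points $x$ near $0$
have parametrizations converging to $\zeta\mapsto(x,\bar x+\zeta)$, in
$C^\infty$ jointly in $(x,\zeta)$. The Implicit Function Theorem and the
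uniqueness in the claim now give
\begin{equation}\label{eq:Psi}
\Psi_k\longrightarrow\Psi_\infty\quad\text{in $C^\infty$ near $x=0$.}
\end{equation}
In particular $\hat f_k\to[\sigma]$ near $0$, and by $(*)$, $\Psi_k|U_k$ is an
immersion for large $k$.

Nondegeneracy on $N_p$ implies that $\lambda_k$ vanishes transversely at
$\Psi_k(p)$, both as a section over $X^\C\times Y^\C$ and as a section over
$X^\C\times Y$. So near this point, \eqref{eq:lag} holds and
$\Lambda_k\cap(X^\C\times Y)$ is a real $2n$-manifold. The immersion $\Psi_k$ is
a local diffeomorphism to that manifold. It therefore locally identifies
$\hat f_k^{-1}(y)$ with the complex analytic set
$\Lambda_k\cap(X^\C\times\{y\})$. This proves (c).

\emph{Step 4: The complex structures.}
Fix $p\in U_k$. Write the tangent space to $X^\C\times Y^\C$ at $\Psi_k(p)$ as
$V\oplus W_\C$. Here $V=V'\oplus V''$, and $W_\C=W\otimes\C$ is the
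complexification of the real tangent space $W=T_{\hat f_k(p)}Y$. Let
$\ell\subset V\oplus W_\C$ be the tangent space to $\Lambda_k$, and put
\[
\ell''=\ell\cap(V''\oplus W_\C),\qquad W''=\text{the projection of $\ell''$ to }W_\C .
\]
These are complex subspaces. We claim that for large $k$:
\begin{itemize}
\item[(i)] $\ell\to V/V''$ is onto, so $\dim_\C\ell''=m$;
\item[(ii)] $d\Psi_k$ induces a real isomorphism $T_pX\to\ell/\ell''$;
\item[(iii)] $\ell''\to W''$ is an isomorphism, and $W\to W_\C/W''$ is a real
isomorphism.
\end{itemize}
Together these form an open condition, so again it suffices to check them in the
limit. On $\Lambda_\infty$, with its coordinates $(x,[v])$, the map
$\ell\to V/V''$ is $dx$. This gives (i) and (ii). Moreover, $\ell''$ is tangent
to a level set of $x$, on which $[u]$ is constant. So $\ell''$ projects
isomorphically onto the space of $[v]$-directions in $W_\C$. This is the
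$(-i)$-eigenspace of the standard complex structure of $Y$, which gives (iii).

We obtain a commutative square
\[
\begin{array}{ccc}
T_pX&\xrightarrow{\ d\hat f_k\ }&W\\[3pt]
\big\downarrow{\scriptstyle\cong}&&\big\downarrow{\scriptstyle\cong}\\[3pt]
\ell/\ell''&\longrightarrow&W_\C/W''
\end{array}
\]
whose bottom arrow is a complex linear map of complex vector spaces. Define
$\hat J_k$ and $\hat I_k$ by declaring the vertical arrows to be complex linear.
They depend smoothly on $p$, and (a) holds. By the preceding paragraph, the same
construction applied to $\Lambda_\infty$ and $\Psi_\infty$ yields the standard
complex structures. So (b) follows from \eqref{eq:Psi} and the convergence
$\lambda_k\to\theta_\infty$. This convergence holds whenever
$|\sigma(0)|\ge\delta$, so by $(*)$, $\hat I_k$ is $\ostd$-tame for large $k$.

It remains to see that $\hat I_k$ preserves $\ostd$. Let $(\alpha_1,\beta_1)$
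and $(\alpha_2,\beta_2)$ lie in $\ell''$. Since $V''$ is isotropic,
\eqref{eq:lag} gives
\[
\ostd(\beta_1,\beta_2)=k\omega(\alpha_1,\alpha_2)=0 .
\]
Thus $W''$ is isotropic. For $\beta\in W$, the definition of $\hat I_k$ says
that $\beta+i\hat I_k\beta\in W''$, where $i$ is now the scalar in $W\otimes\C$.
The real part of the equation
$\ostd(\beta+i\hat I_k\beta,\ \gamma+i\hat I_k\gamma)=0$ is
$\ostd(\beta,\gamma)=\ostd(\hat I_k\beta,\hat I_k\gamma)$, as required.

\emph{Step 5: Critical points in a fiber.}
To prove (d), consider a rescaling with $p_k\in U_k$, and set
$y_k=\hat f_k(p_k)$. By $(*)$, it suffices to show that for large $k$, the
critical points in $\hat f_k^{-1}(y_k)$ do not accumulate at $p_k$. Near
$\Psi_\infty(0)$, choose convergent holomorphic trivializations of the bundles
$E_k$. They turn $\lambda_k$ into convergent holomorphic maps $G_k(\zeta,y)$
with values in $\C^{n+m}$, where $\zeta=(x,\xi)$. Near this point, $G_k$
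restricts to a submersion on $\C^{2n}\times Y$. Hence the projection of the zero
set of this restriction to $Y$ is singular exactly where $\partial_\zeta G_k$
fails to be onto. So $\Psi_k$ locally identifies the critical points in
$\hat f_k^{-1}(y_k)$ with the complex analytic set
\[
K_k=\{\zeta\mid G_k(\zeta,y_k)=0,\ \rank\partial_\zeta G_k(\zeta,y_k)<n+m\}.
\]
The same holds in the limit. By (G3), there is a small closed ball
$\Delta\subset\C^{2n}$, centered at the $\zeta$-component of $\Psi_\infty(0)$,
whose boundary misses $K_\infty$. The defining equations converge, so
$K_k\cap\partial\Delta=\emptyset$ for large $k$. Then $K_k\cap\Delta$ is a
compact analytic subset of an open ball, and hence finite. Since $\Psi_k$ is
injective near $p_k$, this proves (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $(s_k)$ and $\delta$ from Lemma~\ref{lem:generic}, and apply
Theorem~\ref{thm:tool}. We must extend the resulting structures over the region
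where $s_k$ is small. There are no critical points in that region, so linear
algebra will suffice.

Let $T$ be a real linear surjection from an inner product space with a complex
structure $J'$ to a space with a complex structure $I'$. Let $T^+$ be the right
inverse of $T$ with image $(\ker T)^\perp$, and set
\[
\Phi=1-\tfrac12T^+(T+I'TJ'),\qquad\Gamma(T,I',J')=\Phi J'\Phi^{-1},
\]
the latter being defined when $\Phi$ is invertible. The map
$T\Phi=\frac12(T-I'TJ')$ intertwines $J'$ and $I'$. Hence $T$ intertwines the
complex structures $\Gamma(T,I',J')$ and $I'$. If $TJ'=I'T$ to begin with, then
$\Phi=1$ and $\Gamma(T,I',J')=J'$. The construction is smooth in all of the
data.

By (G1), \eqref{eq:nabla} and $(*)$, for large $k$ the derivative $\nabla s_k$
is onto wherever $|s_k|\le4\delta$. Since the limit in \eqref{eq:nabla} is
complex linear, the structure $J^B_k=\Gamma(\nabla s_k,i,J_0)$, formed with the
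metric $g$, is defined on a neighborhood of this set. It converges to $i$ near
$0$ along any rescaling with $|\sigma(0)|<4\delta$. The set $B=s_k^{-1}(0)$ is a
$J_k^B$-complex submanifold of codimension $2m+2$. Off $B$, the derivative of
$[s_k]$ is the composite of $\nabla s_k$ with a complex linear surjection. Thus
$[s_k]$ is a $(J^B_k,i)$-holomorphic submersion on $\{0<|s_k|<4\delta\}$.

On $A_k=\{\frac32\delta<|s_k|<\frac72\delta\}$ we now have two triples,
$([s_k],i,J_k^B)$ and $(\hat f_k,\hat I_k,\hat J_k)$. At $p$, both take values
in the product of two manifolds: the total space of the bundle of
$\ostd$-compatible complex structures over $Y$, and the space of complex
structures on $T_pX$. Fix a metric on the first, and give the second the metric
induced by $g$. Along any rescaling with centers in $A_k$, both triples converge
to $([\sigma],i,i)$ near $0$. So for large $k$, their values at each $p\in A_k$
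are joined by a unique short geodesic. Choose a smooth function
$\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,2\delta]$ and to $1$ on
$[3\delta,\infty)$, and take the point with parameter $\chi(|s_k(p)|)$ on this
geodesic. We obtain a smooth triple $(f,I,J')$ on $X-B$, equal to the first
triple where $|s_k|\le2\delta$ and to the second where $|s_k|\ge3\delta$. It
still converges to $([\sigma],i,i)$ in $C^\infty$ near $0$, along every
rescaling with $\sigma(0)\ne0$. The structure $J'$ extends over $B$ as $J^B_k$.

By (G1), $[\sigma]$ is a submersion at $0$ when $0<|\sigma(0)|\le4\delta$. Hence
for large $k$, $f$ has no critical points with $\delta\le|s_k|\le4\delta$, and
therefore none with $|s_k|\le4\delta$. Moreover $\Gamma(df,I,J')$ is defined on
$A_k$, since the corresponding $\Phi$ tends to $1$. It equals $J'$ unless
$2\delta\le|s_k|\le3\delta$. Define $J$ to be $\Gamma(df,I,J')$ on $A_k$ and
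$J'$ elsewhere. This is a smooth almost-complex structure on $X$ satisfying (a).
It converges to $i$ near $0$ along every rescaling, so it is $\omega$-tame for
large $k$.

For (b), let $L_B=L^k|B$. Choose a tubular neighborhood of $B$, and identify
$L^k$ on it with the pullback of $L_B$. Then $s_k$ defines a map from the
neighborhood to $L_B\otimes\C^{m+1}$. This map is the identity on $B$, and its
normal derivative is the $J$-linear isomorphism induced by $\nabla s_k$. It is
therefore a diffeomorphism near $B$, and it carries $f=[s_k]$ to
projectivization.

For (c), the distance between $f$ and $[s_k]$ tends to $0$ uniformly on $X-B$.
So the two maps are homotopic for large $k$, and
$[s_k]^*\cO(1)\cong L^k|X-B$.

For (d), the critical set of $f$ is a compact subset of $\{|s_k|>4\delta\}$,
where $f=\hat f_k$. Now apply (c) and (d) of Theorem~\ref{thm:tool}.

For (e), we need only consider critical points. Along a rescaling with
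$|\sigma(0)|\ge4\delta$, the standard complex bases of $\C^n$ and $\C^m$ are
eventually complex bases for $J$ and $I$ near $0$. In these bases $df$ is a
complex matrix $T(x)$, which converges to $dF_x$ in $C^1$. The manifolds of
matrices of fixed rank are the orbits of $\GL(n,\C)\times\GL(m,\C)$. So (G2)
says that $(x,H,H')\mapsto H'\,dF_x\,H$ is a submersion at $(0,1,1)$. By $(*)$,
for large $k$ every critical point $p$ is the center of a chart, with complex
bases as above, in which
\[
(x,H,H')\longmapsto H'\,T(x)\,H\in\Hom(\C^n,\C^m)
\]
is a submersion at $(0,1,1)$. Let $e\in\ker T(0)$. Since $m\le n-1$, there are
surjective complex matrices $T_j\to T(0)$ with $T_je=0$. For large $j$ we can
write $T_j=H'_jT(x_j)H_j$ with $(x_j,H_j,H_j')\to(0,1,1)$. Then $x_j$ is a
regular point, $H_je\in\ker T(x_j)$, and $H_je\to e$. Thus $e\in P_p$.
\end{proof}

\section{Proofs of Lemmas \ref{lem:poly} and \ref{lem:generic}}\label{sec:lemmas}

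For the first lemma, we integrate $s_k$ over $X$ against the reproducing kernel
of the ambient projective space. Although $X$ is not a complex submanifold, this
kernel still reproduces holomorphic functions in the limit, because $q$ is
$J_0$-invariant.

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Using the measures determined by $g$, set
\[
c(p)=\int_{T_pX}e^{-q(a)/2-\pi g(a,a)/2}\,da,\qquad
Q_k(z)=k^n\int_X\bigl(z\cdot\overline{\hat p'}\bigr)^k\,s_k(\hat p')\,\frac{dp'}{c(p')} .
\]
Here $\hat p'$ is any unit vector over $p'$; the integrand does not depend on
its choice. Clearly $Q_k$ is a homogeneous polynomial map of degree $k$.

Fix a frame at $p$, and let $z=\hat p+z^{(1)}+z^{(2)}+\cdots$ be the Taylor
expansion of the corresponding lift. Horizontality along rays gives, on the real
locus,
\begin{equation}\label{eq:taylor}
\overline{\hat p}\cdot z^{(1)}=0,\qquad
\overline{\hat p}\cdot z^{(2)}=-\tfrac12|z^{(1)}|^2 .
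\end{equation}
The first identity persists on $\C^{2n}$. Let $\vartheta\in[0,\pi/2]$ be the
angle between the lines $p$ and $p'$. Since $X$ is compact, connected and
embedded, $\vartheta$ is comparable to the $g$-distance $d(p,p')$. At a point of
$\C^{2n}$ of small norm $\rho$, we thus have
\[
\bigl|z\cdot\overline{\hat p'}\bigr|\le\cos\vartheta+C\rho\sin\vartheta+C\rho^2
\le\exp\bigl(C'\rho^2-\varepsilon\,d(p,p')^2\bigr),
\]
with positive constants independent of the frame and of $p'$. Therefore
\begin{equation}\label{eq:gauss}
\bigl|z_k(x,\xi)\cdot\overline{\hat p'}\bigr|^k\le
\exp\bigl(C'|(x,\xi)|^2-\varepsilon k\,d(p,p')^2\bigr).
\end{equation}
Since $|s_k|\le C_0$, the holomorphic maps $Q_k\circ z_k$ are uniformly bounded
on each compact subset of $\C^{2n}$. A holomorphic function on $\C^{2n}$ is
determined by its restriction to the real locus. So by Montel's Theorem, it
suffices to prove pointwise convergence there.

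For real points $x,x'\in\C^n$, the definitions of $q$ and $\ostd$ give
\[
z^{(1)}(x)\cdot\overline{z^{(1)}(x')}=q(x,x')-\pi i\,\omega(x,x')
=q(x,x')+\tfrac\pi2(x\cdot\bar x'-\bar x\cdot x').
\]
Together with \eqref{eq:taylor}, this shows that along a rescaling
\[
\bigl(z_k(x,\bar x)\cdot\overline{z_k(x',\bar x')}\bigr)^k\longrightarrow
\exp\bigl(-\tfrac12q(x-x')+\tfrac\pi2(x\cdot\bar x'-\bar x\cdot x')\bigr),
\]
where $q$ is read in the limiting frame, with center $p_\infty$. By
\eqref{eq:gauss}, the part of $X$ outside the chart contributes nothing in the
limit, and dominated convergence applies inside it. Substituting $x'=x+a$, we
obtain
\[
Q_k(z_k(x,\bar x))\longrightarrow\frac{e^{-\pi|x|^2/2}}{c(p_\infty)}
\int_{\C^n}e^{-q(a)/2-\pi|a|^2/2}\;e^{-\pi\bar x\cdot a}\sigma(x+a)\,da ,
\]
the integral being absolutely convergent. Its Gaussian factor is invariant under
$a\mapsto e^{it}a$, and the remaining factor is holomorphic in $a$. Averaging
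over $t$ replaces the latter by its value $\sigma(x)$ at $a=0$. So the limit is
$e^{-\pi|x|^2/2}\sigma(x)$.
\end{proof}

For the second lemma, let $\cJ^r$ be the vector space of $r$-jets at $0$ of
holomorphic maps $\C^n\to\C^{m+1}$. Call a subset of $\cJ^r$ \emph{invariant} if
it is preserved by holomorphic coordinate changes of $\C^n$ fixing $0$, and by
multiplication by nonvanishing holomorphic functions. The \emph{holomorphic
$r$-jet} of $s_k$ at $p$ consists of $s_k(p)$ and its symmetrized iterated
$(1,0)$ covariant derivatives up to order $r$. A frame at $p$, rescaled to be
unitary for $kg$, identifies this jet with an element of $\cJ^r$. By
\eqref{eq:nabla}, along a rescaling the holomorphic $r$-jets at $p_k$ converge
to the $r$-jet of $\sigma$ at $0$.

\begin{thm}[{Auroux \cite[Theorem~1.1 and Proposition~3.1]{A3}}]\label{thm:auroux}
Let $Z\subset\cJ^r$ be a closed, invariant algebraic subset of complex
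codimension greater than $n$. Then there are $\eta>0$ and an asymptotically
holomorphic sequence $(s_k)$ whose holomorphic $r$-jets have distance at least
$\eta$ from $Z$, at all points and for all large $k$.
\end{thm}

\noindent
Auroux proves uniform transversality to any finite, invariant Whitney
stratification by complex submanifolds. The statement above is the case of the
canonical Whitney stratification of $Z$. All of its strata have codimension
greater than $n$, so uniform transversality means staying a uniform distance
away from them.

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
Call a holomorphic germ $\sigma$ at $0$ \emph{bad} if it violates (G2) or (G3),
or if $\sigma(0)=0$ and $d\sigma_0$ is not onto. Let $Z\subset\cJ^r$ be the
Zariski closure of the set of $r$-jets of bad germs. It is invariant, since
badness is. We will show that $Z$ has codimension greater than $n$ when $r$ is
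large. Granting this, take $(s_k)$ from Theorem~\ref{thm:auroux}. The $r$-jets
at $0$ of the limits of all rescalings lie in one compact set disjoint from $Z$.
This gives (G2) and (G3). On the compact subset where $d\sigma_0$ is not onto,
$|\sigma(0)|$ is positive and so has a positive lower bound. This gives (G1) for
a suitable $\delta$.

We treat the three kinds of bad germs separately. The jets with $\sigma(0)=0$
and $d\sigma_0$ not onto have codimension $(m+1)+(n-m)=n+1$. On the Zariski open
set where a given component $\sigma_j$ is nonzero at $0$, the jet of $\sigma$ is
algebraically equivalent to the pair consisting of the jets of $\sigma_j$ and of
$F=(\sigma_l/\sigma_j)_{l\ne j}$. So for the other two kinds, we may count
codimensions among jets of maps $F:\C^n\to\C^m$.

Suppose that (G2) fails. The manifold of matrices having the rank of $dF_0$ has
normal space $\Hom(\ker dF_0,\coker dF_0)$, of some dimension $d\ge1$. Failure
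of transversality means that some nonzero functional $\alpha$ on this space
annihilates all first derivatives of $x\mapsto dF_x$ at $0$. Write
$\alpha=\sum_l e_l\otimes\gamma_l$, with nonzero $e_l\in\ker dF_0$ and linearly
independent functionals $\gamma_l$ on $\coker dF_0$. The condition is that
\[
\sum_l\gamma_l\bigl(d^2F_0(e_l,\cdot)\bigr)=0\in(\C^n)^*.
\]
As $d^2F_0$ varies, the left side takes every value. So for fixed $dF_0$ and
$\alpha$, these are $n$ independent linear conditions. The line spanned by
$\alpha$ depends on $d-1$ parameters. Hence the jets violating (G2) form a
constructible set of codimension at least $d+n-(d-1)=n+1$.

For (G3) we use a classical argument of Tougeron \cite{To}. In the local ring
$(\cO,\mathfrak m)$ of $\C^n$ at $0$, let $\mathfrak a_F$ be the ideal generated
by the components of $F-F(0)$ and the $m\times m$ minors of $dF$. By the
Nullstellensatz, (G3) holds exactly when $\mathfrak a_F$ has finite colength.
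The inequality
\[
\dim\cO/(\mathfrak a_F+\mathfrak m^r)\ge r
\]
is a rank condition on the $r$-jet of $F$, and defines a closed algebraic set
$Z_r$ of $r$-jets. If the inequality fails, then
$\mathfrak a_F+\mathfrak m^j=\mathfrak a_F+\mathfrak m^{j+1}$ for some $j<r$, so
$\mathfrak m^j\subset\mathfrak a_F$ by Nakayama's Lemma. Thus the $r$-jet of $F$
lies in $Z_r$ exactly when $\mathfrak a_F$ has colength at least $r$. In
particular, $Z_r$ contains the jets of all germs violating (G3), and for $r'>r$
the set $Z_{r'}$ lies in the preimage of $Z_r$.

Every $r$-jet has a representative for which the colength is finite. Indeed, let
$F$ be a polynomial representative, and for an $m\times n$ matrix $H$ put
$F_H(x)=F(x)+H(x_1^{r+1},\dots,x_n^{r+1})$. The map $(x,H)\mapsto F_H(x)$ is a
submersion where $x\ne0$. By Sard's Theorem, $F(0)$ is then a regular value of
$F_H|\C^n-\{0\}$ for almost every $H$. Apply this to one jet in each irreducible
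component of $Z_r$. We find that for large $r'$, the set $Z_{r'}$ contains no
irreducible component of the preimage of $Z_r$, and so has strictly larger
codimension than $Z_r$. After finitely many such steps the codimension exceeds
$n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:weak}}

This section is independent of the preceding two. Gompf splices local
almost-complex structures by forming a convex combination $A$ and replacing it
by the complex structure $j(A)=A(-A^2)^{-1/2}$, which is defined when $A$ has no
real eigenvalues \cite[Corollary~4.2]{G1}. Both technical conditions serve to
control this operation. Part (b) of the next proposition answers
\cite[Question~4.3]{G1}.

\begin{prop}\label{prop:linear}
Let $A=\sum t_\alpha J_\alpha$ be a convex combination of complex structures on
a symplectic vector space $(V,\omega)$.
\begin{itemize}
\item[(a)] If every $J_\alpha$ is $\omega$-compatible, then the eigenvalues of
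$A$ lie in the closed set $S=\{\mu\in i\R:|\mu|\ge1\}$.
\item[(b)] If every $J_\alpha$ is $\omega$-tame, then $j(A)$ is defined and
$\omega$-tame.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $v=v_1+iv_2\in V\otimes\C$ be an eigenvector of $A$ with eigenvalue
$\mu$, and extend $\omega$ bilinearly. The number
$\omega(\bar v,v)=2i\,\omega(v_1,v_2)$ is imaginary. In the inner product
$\omega(\cdot,J_\alpha\cdot)$, for which $J_\alpha$ is orthogonal, we have
\[
\omega(\bar v,J_\alpha v)=|v_1|^2+|v_2|^2\ge2|\omega(v_1,v_2)|=|\omega(\bar v,v)|.
\]
Hence $\mu\,\omega(\bar v,v)=\sum t_\alpha\,\omega(\bar v,J_\alpha v)$ is real,
positive, and at least $|\omega(\bar v,v)|$. It follows that $\mu\in S$.

(b) We have $\omega(w,Aw)>0$ for $w\ne0$, so $A$ has no real eigenvalues. The
standard integral formula for the inverse square root gives
\[
j(A)=\frac2\pi\int_0^\infty A(t^2-A^2)^{-1}\,dt
=\frac1\pi\int_0^\infty\bigl[(t-A)^{-1}+(-t-A)^{-1}\bigr]\,dt .
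\]
For $t\in\R$ and $v\ne0$, put $w=(t-A)^{-1}v$. Then
\[
\omega\bigl(v,(t-A)^{-1}v\bigr)=\omega\bigl((t-A)w,w\bigr)=\omega(w,Aw)>0 .
\]
Integrating, we obtain $\omega(v,j(A)v)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
In \cite{G1}, wrapped critical points are needed only for Lemma~3.2(a). That
lemma concerns a map $T$ from an oriented bundle of rank $2n$ to a symplectic
bundle of rank $2n-2$, and local complex structures $J_\alpha$ on the source
that are compatible with $T$. Its proof forms $A=\sum\rho_\alpha J_\alpha$ with
a partition of unity, and uses the wrapped condition solely to show that $A$ has
no real eigenvalues. We derive this from the lemma's other hypothesis, that
regular points are dense off the closed set where $A$ is a prescribed complex
structure. (For hyperpencils, the proof of \cite[Theorem~2.11]{G1} deduces this
density from Condition (3) alone.)

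At a regular point, $A$ preserves the plane $\ker T$. All the $J_\alpha$ induce
the same orientation on this plane, so they are compatible with one area form on
it. On the quotient by $\ker T$, they are compatible with the symplectic form of
the target. Applying Proposition~\ref{prop:linear}(a) to the plane and to the
quotient, we see that the spectrum of $A$ lies in $S$. Since $A$ is continuous
and $S$ is closed, the same is true at all limits of regular points. As $S$
contains no real number, this proves (a).

For (b), compatibility is needed in \cite{G1} only to ensure that the spliced
structure is again tame, and Gompf shows that it can be replaced by taming
throughout once his Question~4.3 is answered affirmatively
\cite[Remark~2.5(e) and Section~4]{G1}. That answer is
Proposition~\ref{prop:linear}(b).
\end{proof}

\end{document}
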